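\documentclass[envcountsect,11pt]{llncs}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\APX}{\mathsf{APX}}
\newcommand{\CAP}{\mathsf{CAP}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Up}{\mathsf{Up}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}
\title{Black-Box Truthful Mechanisms for Covering Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Many purchases are \emph{covering problems}: a buyer must hire a set of sellers that together can do a job, and hiring more sellers never hurts feasibility. Each of the $n$ sellers has one private cost, and the goal is to minimize the total cost of the hired set. We ask whether an arbitrary approximation algorithm for such a problem can be turned into a truthful mechanism with a comparable worst-case ratio. For general single-parameter problems such reductions are known to lose a polynomial factor. We show that for covering problems a logarithmic factor suffices. Given any $\alpha$-approximation algorithm as a blackbox, we obtain a polynomial time, individually rational and universally truthful mechanism with ratio $O(\alpha\log n)$. We then show that a single random string of polynomial length works for all bids at once. Hence every covering problem with a polynomial time $\alpha$-approximation has a \emph{deterministic} truthful mechanism that is computed by polynomial-size circuits and has ratio $O(\alpha\log n+\log N)$, where $N$ is the input length.
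\end{abstract}

\section{Introduction}
A company that leases links to connect its offices, or an agency that hires contractors to cover a region, must assemble a team from sellers whose costs it does not know. Some teams can do the job and others cannot, and a team that can do the job still can after it is enlarged. The buyer would like a feasible team of small total cost. Steiner problems, survivable network design, set cover, and cut and deletion problems all have this form. Most of them are NP-hard, and there is a large body of approximation algorithms for them.

The difficulty is that these algorithms cannot be used as they are when sellers bid strategically. The VCG mechanism needs an exact optimum, and for cost minimization its truthful variants are either optimal or arbitrarily far from optimal~\cite{NR}. A deterministic algorithm admits truthful payments only if it is \emph{monotone}, meaning that a hired seller stays hired when it lowers its bid~\cite{AT,Mye}. Algorithms based on iterative rounding, local search or metric embeddings come with no such promise. One would therefore like a \emph{black-box reduction}, which repairs any algorithm using only its input-output behavior. Chawla, Immorlica and Lucier~\cite{CIL} proved that for general single-parameter welfare problems every such reduction loses a polynomial factor in the worst-case ratio. For packing (downward-closed) problems there is a reduction whose loss is logarithmic in the range of the values~\cite{BLP}. For covering problems the question has been open. We know of no earlier general worst-case guarantee better than the factor $n$ obtained by hiring sellers in order of increasing bid until the team is feasible.

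\medskip\noindent{\bf Our Results.}
We give a black-box reduction with logarithmic loss for all single-parameter covering problems. It uses no prior, no relaxation and no structure of the algorithm. In Section~\ref{sec:rand} we turn any $\alpha$-approximation algorithm into an individually rational and universally truthful mechanism. It makes $O(n\log n)$ calls to the algorithm, always hires a feasible team, and has expected cost $O(\alpha\log n)$ times the optimum. The bound does not depend on the range of the costs.

In Section~\ref{sec:det} we obtain a guarantee that holds on every input instead of in expectation. For inputs of length $N$, the second mechanism reads a string of $\mathrm{poly}(N)$ bits. For all but an exponentially small fraction of the strings, it is a deterministic truthful mechanism with ratio $O(\alpha\log n+\log N)$ on all bids. The existence of a gap between efficient algorithms and efficient truthful mechanisms for single-parameter problems is highlighted as an open problem in~\cite{CIL}. Our result shows that for covering problems, and in the model of polynomial-size circuits, this gap is at most logarithmic.

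Two limitations should be stated. We prove no lower bound, so a constant loss may be possible. Also, the string used by the deterministic mechanism is easy to sample, but we do not construct it deterministically.

\medskip\noindent{\bf Related Work.}
Reductions with little or no loss are known under extra assumptions on the algorithm or the problem. Briest, Krysta and V\"ocking~\cite{BKV} derive monotone approximation schemes from pseudo-polynomial exact algorithms. For packing problems, Lavi and Swamy~\cite{LS} handle algorithms that certify an integrality gap, and Dughmi and Roughgarden~\cite{DR} handle fully polynomial approximation schemes. Both obtain truthfulness in expectation. Huang, Wang and Zhou~\cite{HWZ} treat symmetric problems, and Suksompong~\cite{Suk} studies the downward-closed case further. With a known product prior, Hartline and Lucier~\cite{HL} preserve the expected objective under the weaker notion of Bayesian incentive compatibility. Lower bounds for dominant-strategy reductions that preserve expected welfare appear in~\cite{GLT,QLB}.

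The closest work on covering is by Minooei and Swamy. In~\cite{MS12} they give a truthful-in-expectation reduction for multidimensional facility location, which applies to algorithms that preserve Lagrangian multipliers. In~\cite{MS13} they use LP-relative algorithms to minimize payments under a known correlated prior. Threshold mechanisms and the freedom to enlarge a solution, both of which we use, also appear in~\cite{MS12}.

Random perturbation of bids has been used before, to make exact optimization tractable~\cite{DR} and to compute payments for rules that are already monotone~\cite{BKS}. We use it to limit what the blackbox can do when a single seller deviates. Derandomizing an auction by choosing one outcome for each bid vector goes back to Aggarwal et al.~\cite{AFG}. We make these choices with the two-phase method of Beck and Alon~\cite{Alo,Bec}, run as a local computation with limited independence~\cite{ARVX,RTVX} on the space of bid vectors.

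\section{Preliminaries}\label{sec:prelim}
\paragraph{Covering Problems.}
There is a set $E$ of $n\ge2$ sellers and a family $\F\subseteq2^E$ of \emph{feasible} sets. The family is upward closed and $\emptyset\notin\F$. As usual, no seller is indispensable, that is, $E\setminus\{e\}\in\F$ for all $e$. Otherwise no finite payment is truthful. For a positive vector $x$ we write $x(S)=\sum_{e\in S}x_e$ and $\OPT(x)=\min_{S\in\F}x(S)$. The vector $(p,x_{-e})$ is $x$ with $x_e$ replaced by $p$. Logarithms are in base two, and powers of two may have negative exponents.

\paragraph{The Blackbox.}
We access $\F$ only through a deterministic algorithm $\APX$. On a positive vector $x$ it returns a feasible set with $x(\APX(x))\le\alpha\,\OPT(x)$, where $\alpha\ge1$ is a known rational number. One call tests whether a set $X$ is feasible: give price $1$ to the sellers in $X$ and a price above $\alpha n$ to the others. Then $X\in\F$ if and only if the answer is contained in $X$.

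\paragraph{Mechanisms.}
Seller $e$ has a private cost $c_e>0$ and submits a bid $b_e>0$. A mechanism hires a set $H\in\F$ and pays its members. The utility of a hired seller is its payment minus its cost, and the utility of any other seller is zero.

\paragraph{Individual Rationality:} Every hired seller is paid at least its bid.

\paragraph{Truthfulness:} For all bids of the others, bidding $c_e$ maximizes the utility of $e$. A randomized mechanism is \emph{universally truthful} if this holds for every outcome of its coins.

\paragraph{Approximation:} A mechanism has ratio $\beta$ if $\Ex[c(H)]\le\beta\,\OPT(c)$ for all $c$ under truthful bidding.

\paragraph{Bottleneck Prices.}
The \emph{bottleneck price} of $e$ is
\[
u_e(x)=\min\bigl\{t:\ \{j\ne e: x_j\le t\}\in\F\bigr\}.
\]
It does not depend on $x_e$, and binary search finds it with $O(\log n)$ feasibility tests.

\begin{lemma}\label{lem:bottle}
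For every positive vector $x$:
\begin{enumerate}
\item[(i)] $\OPT(x)\le n\,u_e(x)$ for all $e\in E$;
\item[(ii)] $\sum_{e\notin O}u_e(x)/n\le x(O)$ for all $O\in\F$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $\{j\neq e:x_j\le u_e(x)\}$ is feasible, which gives (i). If $e\notin O$, then upward closure gives $u_e(x)\le\max_{j\in O}x_j\le x(O)$, and (ii) follows.\qed
\end{proof}

Hiring every $e$ with $b_e\le u_e(b)$ at the price $u_e(b)$ is the truthful $n$-approximation mentioned in the introduction. We therefore assume $\alpha\le n$.

\paragraph{Random Multipliers.}
Let $L=\lceil3\log n\rceil+3$, so that $2^L\ge\max\{n^3,12n^2\}$. A \emph{multiplier vector} $\xi$ has independent coordinates. Each equals $2^t$ with probability $2^{-(t+1)}$ for $t=1,\dots,L$, and equals $1$ otherwise. Direct calculation gives
\begin{equation}\label{eq:xi}
\Pr[\xi_e=2^t]\ge2^{-(t+1)}\ \ (0\le t\le L),\qquad
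\Ex[\xi_e]\le\frac{L+2}{2},\qquad
\Pr[\xi_e>z]\le\frac1z\ \ (z\ge1).
\end{equation}
We write $\xi a$ for the coordinatewise product. Throughout, the \emph{rounded bid} $a_e$ is the least power of two that is at least $b_e$.

\section{A Mechanism for Covering Problems}\label{sec:rand}
We first explain the idea behind Mechanism~1. Any algorithm for a covering problem can be made monotone: hire every seller that the algorithm would choose at its actual bid or at some higher bid. The result is feasible, but it can be very expensive. Suppose that the optimum costs $1$ and that there are many useless sellers of cost $1/2$. A $2$-approximation may add a useless seller whenever that seller is the only one asking for $1$. The repair then hires all of them.

The blackbox can behave in this way because it sees the deviations one at a time. We therefore let many of them happen at once, by multiplying each bid by $2^t$ with probability about $2^{-t}$. A seller that deviates now looks exactly like a seller that was perturbed. If the blackbox chose many sellers at higher bids, it would violate its own guarantee on the perturbed input. Each value of $t$ adds a constant multiple of the optimum to the expected perturbed optimum. Only $O(\log n)$ values of $t$ are needed, because sellers far below their bottleneck price can simply be hired.

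\medskip\noindent\fbox{\parbox{0.97\textwidth}{
{\bf Mechanism 1.} Input: bids $b$.
\begin{enumerate}
\item Compute the rounded bids $a$, draw a multiplier vector $\xi$, and set $x=\xi a$.
\item For each $e$, let $\pi_e$ be the largest power of two $p$ such that $p\le u_e(x)/n$ or $e\in\APX(p,x_{-e})$.
\item Set $\theta_e=\pi_e/\xi_e$. Hire $e$ if and only if $b_e\le\theta_e$, and in that case pay it $\theta_e$.
\end{enumerate}}}

\begin{theorem}\label{thm:rand}
Mechanism~1 is individually rational and universally truthful, and it always hires a feasible set. It runs in polynomial time with $O(n\log n)$ calls to $\APX$, and its ratio is at most $1+(2\alpha+1)(L+2)=O(\alpha\log n)$.
\end{theorem}

We record two facts. First, by Lemma~\ref{lem:bottle}(i) and $\alpha\le n$,
\begin{equation}\label{eq:range}
e\in\APX(p,x_{-e})\quad\Longrightarrow\quad p\le\alpha\,\OPT(p,x_{-e})\le n^2u_e(x),
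\end{equation}
so $\pi_e$ is well defined. Second, $\theta_e$ is a power of two, so $e$ is hired if and only if $a_e\le\theta_e$, that is, $x_e\le\pi_e$.

\subsection{Approximation}
The following lemma charges all single-seller deviations to one run on the perturbed bids.

\begin{lemma}\label{lem:key}
Let $B$ be any map from positive vectors to subsets of $E$, let $a$ be a positive vector, and let $x=\xi a$. Then
\[
\Ex\Bigl[\sum_{e\in E}\sum_{t=0}^{L}a_e\,\mathbf 1[e\in B(2^ta_e,x_{-e})]\Bigr]\le2\,\Ex[x(B(x))].
\]
\end{lemma}
\begin{proof}
Since $x_{-e}$ is independent of $\xi_e$, we have
$\Pr[e\in B(2^ta_e,x_{-e})]=\Pr[e\in B(x)\mid\xi_e=2^t]$.
By \eqref{eq:xi}, $a_e\le2\cdot2^ta_e\Pr[\xi_e=2^t]$. Hence the left-hand side is at most
\[
2\sum_{e}\sum_{t=0}^L2^ta_e\Pr[\xi_e=2^t\text{ and }e\in B(x)]=2\,\Ex[x(B(x))].
\]
\qed
\end{proof}

\begin{lemma}
Under truthful bidding, $\Ex[c(H)]\le(1+(2\alpha+1)(L+2))\,\OPT(c)$.
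\end{lemma}
\begin{proof}
Let $O$ be optimal for $c$. Since $a\le2c$, \eqref{eq:xi} gives $\Ex[x(O)]\le(L+2)\,\OPT(c)$. Let $H_1$ consist of the hired sellers with $a_e\le u_e(x)/n$, and let $H_2=H\setminus H_1$. By Lemma~\ref{lem:bottle}(ii),
\[
c(H_1)\le c(O)+\sum_{e\notin O}u_e(x)/n\le\OPT(c)+x(O).
\]
If $e\in H_2$, then $u_e(x)/n<a_e\le x_e\le\pi_e$. So $\pi_e$ satisfies the second condition of Step~2, namely $e\in\APX(\pi_e,x_{-e})$. By \eqref{eq:range}, $\pi_e\le n^2u_e(x)<n^3a_e$. Thus $\pi_e=2^ta_e$ for some $0\le t\le L$. Lemma~\ref{lem:key} with $B=\APX$ gives
\[
\Ex[c(H_2)]\le2\,\Ex[x(\APX(x))]\le2\alpha\,\Ex[x(O)].
\]
Adding the two bounds proves the lemma.\qed
\end{proof}

\subsection{Truthfulness}\label{sec:truth}
Fix $\xi$ and the bids of the other sellers. These determine $x_{-e}$ and hence $\theta_e$. So seller $e$ can only choose between utility $\theta_e-c_e$, by bidding at most $\theta_e$, and utility zero. Bidding $c_e$ selects the better of the two.

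\subsection{Individual Rationality}\label{sec:ir}
A hired seller receives $\theta_e$, and it is hired only if $b_e\le\theta_e$.

\subsection{Feasibility and Running Time}
If $e\in\APX(x)$, then $p=x_e$ qualifies in Step~2, so $x_e\le\pi_e$. Hence $H\supseteq\APX(x)$, and $H$ is feasible. By \eqref{eq:range}, Step~2 only has to call $\APX$ on the $O(\log n)$ powers of two in $(u_e(x)/n,\,n^2u_e(x)]$. Together with the computation of the bottleneck prices, this makes $O(n\log n)$ calls. The proof of Theorem~\ref{thm:rand} is complete.

\subsection{Remarks}\label{sec:remarks}
Suppose that $\APX$ is randomized, always feasible and $\alpha$-approximate in expectation, and that feasibility can be tested directly. Draw its coins once, independently of $\xi$, and use them in all calls. Replace each answer by the set of the $n$-approximation from Section~\ref{sec:prelim} whenever that set is cheaper. Then \eqref{eq:range} holds with $n$ in place of $\alpha$, and the rest of the proof is unchanged.

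\section{Deterministic Mechanisms}\label{sec:det}
Fixing $\xi$ in Mechanism~1 gives a deterministic truthful mechanism, but that mechanism may be bad on some bids. In this section we make a separate random choice for each bid vector. The extra cost of restoring monotonicity then becomes a sum of independent terms. The rare bid vectors where this sum is large can be corrected locally.

Let $N\ge n$, and assume that all costs and bids lie in $[2^{-N},2^N]$. Let $P=\{2^{-N},\dots,2^N\}$ be the set of powers of two in this range. We call the elements of $\A=P^E$ \emph{profiles}. Note that $|\A|=(2N+1)^n\le2^{2N^2}$. We use the parameters
\[
\lambda=\alpha(L+2),\quad \Delta=nL,\quad D=\Delta^2+1,\quad s=2N^2+3N+1,\quad K=\lceil\log(2sD^8)\rceil,
\]
and let $R$ be the least power of two with $R\ge36n^2(L+1)^2(s+1)$. Thus $K=O(\log N)$, and $s$, $D$ and $R$ are polynomial in $N$.

The mechanism reads a string $\rho$ that encodes two objects, which are independent when $\rho$ is uniform:
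\begin{itemize}
\item independent multiplier vectors $\xi^1,\dots,\xi^{2R}$;
\item a function $h:\A\to\{1,\dots,R\}$ whose values are uniform and $s\Delta$-wise independent.
\end{itemize}
For $h$, embed $\A$ in an explicit field of size $2^q\ge\max\{|\A|,R\}$ with $q=\mathrm{poly}(N)$, evaluate a random polynomial of degree less than $s\Delta$, and keep $\log R$ bits. So $\rho$ has length $\mathrm{poly}(N)$, and its format depends only on $n$ and $N$.

\medskip\noindent\fbox{\parbox{0.97\textwidth}{
{\bf Mechanism 2.} Input: bids $b$ and a string $\rho$. The string determines a feasible set $W(v)$ for every profile $v$, as described in Sections~\ref{sec:lists} and~\ref{sec:choose}.
\begin{enumerate}
\item Compute the rounded bids $a\in\A$.
\item For each $e$, let $\theta_e$ be the largest $p\in P$ such that $p\le u_e(a)/n$ or $e\in W(p,a_{-e})$. If there is no such $p$, let $\theta_e=0$.
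\item Hire $e$ if and only if $b_e\le\theta_e$, and in that case pay it $\theta_e$.
\end{enumerate}}}

\begin{theorem}\label{thm:det}
For every $\rho$, Mechanism~2 is deterministic, individually rational and truthful, hires a feasible set, and runs in time $\mathrm{poly}(N)$ with access to $\APX$. For uniformly random $\rho$, with probability at least $1-2^{-3N}$ it satisfies
\[
c(H)\le(4+432\lambda+48K)\,\OPT(c)=O(\alpha\log n+\log N)\,\OPT(c)
\]
simultaneously for all cost vectors $c$.
\end{theorem}

\begin{corollary}\label{cor:circuits}
Every covering problem with a deterministic polynomial time $\alpha$-approximation algorithm has a deterministic, individually rational and truthful mechanism that is computed by polynomial-size circuits and has ratio $O(\alpha\log n+\log N)$. Here $N\ge n$ bounds the length of the instance and of each bid.
\end{corollary}
\begin{proof}
Fix $n$ and $N$. There are at most $2^{N+1}$ instances and $2^{N+1}2^{-3N}<1$, so one string $\rho$ works for all of them. Wire this string into the circuit.\qed
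\end{proof}

\subsection{Lists of candidate sets}\label{sec:lists}
For concentration we need sets that contain no very expensive seller. Define the \emph{score} of a feasible set $S$ under $x$ as $x(S)+\lambda\max_{j\in S}x_j$. The procedure $\CAP(x)$ considers each $\tau\in\{x_j:j\in E\}$ for which $X_\tau=\{j:x_j\le\tau\}$ is feasible. It calls $\APX$ with prices $x$ on $X_\tau$ and a price above $\alpha\,x(E)$ elsewhere, which yields a subset of $X_\tau$. It returns the answer of least score under $x$, and we denote that score by $\sigma(x)$. Ties, here and below, are broken in a fixed order. Taking $\tau=\max_{j\in O}x_j$ shows that
\begin{equation}\label{eq:cap}
\sigma(x)\le\alpha\,x(O)+\lambda\max_{j\in O}x_j\qquad\text{for all }O\in\F.
\end{equation}

For a profile $a$, compute $\CAP(\xi^ka)$ for $k=1,\dots,2R$, and keep the $R$ candidates with the smallest values $\sigma(\xi^ka)$. Call them $S_1(a),\dots,S_R(a)$.

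A \emph{raise} of $a$ is a profile $v=(2^ta_e,a_{-e})\in\A$ with $1\le t\le L$ and $a_e>u_e(a)/n$. Let $\Up(a)$ be the set of raises of $a$. Then $|\Up(a)|\le\Delta$, and every profile is a raise of at most $\Delta$ profiles. If $v\in\Up(a)$ raises seller $e$, then choosing the $r$th candidate at $v$ puts the \emph{load}
\[
\ell_{a,v}(r)=a_e\,\mathbf 1[e\in S_r(v)]
\]
on $a$. Let $\bar\ell_{a,v}$ be the average of this load over $r$, and let $\mu(a)=\sum_{v\in\Up(a)}\bar\ell_{a,v}$. Let $\omega(a)>0$ be the maximum of $\min_ja_j$ and all the loads $\ell_{a,v}(r)$.

\begin{lemma}\label{lem:lists}
With probability at least $1-2^{-3N-1}$, the following hold for all profiles $a$ and all $r$:
\begin{enumerate}
\item[(i)] $a(S_r(a))\le12\lambda\,\OPT(a)$, and $a_j\le12\,\OPT(a)$ for all $j\in S_r(a)$;
\item[(ii)] $\omega(a)\le12\,\OPT(a)$ and $\mu(a)\le51\lambda\,\OPT(a)$.
\end{enumerate}
\end{lemma}
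\begin{proof}
Fix $a$, let $O$ be optimal for $a$, and let $x=\xi a$ for a multiplier vector $\xi$. We define two events for $a$.

By \eqref{eq:xi} and Markov's inequality, $x(O)>4(L+2)a(O)$ has probability at most $1/8$. By \eqref{eq:xi}, the probability that some $j\in O$ has $x_j>8a(O)$ is at most $\sum_{j\in O}a_j/(8a(O))=1/8$. So \eqref{eq:cap} gives $\sigma(x)\le12\lambda\,\OPT(a)$ with probability at least $3/4$. The \emph{first event} is that $\sigma(\xi^ka)\le12\lambda\,\OPT(a)$ for at least $R$ indices $k$. By Hoeffding's inequality it fails with probability at most $\exp(-R/4)$.

Let $B_a(y)=\CAP(y)$ if $\sigma(y)\le12\lambda\,\OPT(a)$, and $B_a(y)=\emptyset$ otherwise. Put
\[
Z(\xi)=\sum_{e}\sum_{t=0}^La_e\,\mathbf 1[e\in B_a(2^ta_e,(\xi a)_{-e})].
\]
Lemma~\ref{lem:key} gives $\Ex[Z]\le24\lambda\,\OPT(a)$. By the definition of the score,
\begin{equation}\label{eq:small}
e\in B_a(y)\quad\Longrightarrow\quad y_e\le12\,\OPT(a).
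\end{equation}
Hence $0\le Z\le12n(L+1)\,\OPT(a)$. The \emph{second event} is that the average of $Z(\xi^1),\dots,Z(\xi^{2R})$ is at most $25\lambda\,\OPT(a)$. Since $\lambda\ge1$, Hoeffding's inequality bounds its failure probability by $\exp(-R/(36n^2(L+1)^2))$.

Each of the two failure probabilities is at most $2^{-s-1}$. So both events hold for all profiles, except with probability $|\A|2^{-s}\le2^{-3N-1}$. Assume that they do. Every kept candidate of $a$ then has score at most $12\lambda\,\OPT(a)$. Since $a\le\xi^ka$, this proves (i).

For (ii), raises of sellers in $O$ have loads at most $\OPT(a)$, and they contribute at most $L\,a(O)\le\lambda\,\OPT(a)$ to $\mu(a)$. Now let $v=(2^ta_e,a_{-e})$ be a raise with $e\notin O$, so that $\OPT(v)\le\OPT(a)$. Suppose that $\CAP(\xi^kv)$ is kept at $v$ and contains $e$. The first event for $v$ gives $\sigma(\xi^kv)\le12\lambda\,\OPT(a)$, so $e\in B_a(\xi^kv)$. By \eqref{eq:small}, Lemma~\ref{lem:bottle}(i) and the definition of a raise,
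\[
a_e\le\xi^k_e\,2^ta_e\le12\,\OPT(a)\le12n\,u_e(a)<12n^2a_e\le2^La_e.
\]
This bounds the load by $12\,\OPT(a)$, and as $\min_ja_j\le\OPT(a)$, it proves the bound on $\omega(a)$. It also shows that the load is the term of $Z(\xi^k)$ indexed by $e$ and $t+\log\xi^k_e\le L$. For fixed $k$, distinct raises give distinct terms. So these raises contribute at most $\frac1R\sum_{k=1}^{2R}Z(\xi^k)\le50\lambda\,\OPT(a)$ to $\mu(a)$.\qed
\end{proof}

\subsection{Choosing one candidate for each profile}\label{sec:choose}
Fix the lists. We will choose an index $r_v$ for every profile $v$ and set $W(v)=S_{r_v}(v)$. For $V\subseteq\Up(a)$, define
\[
\Phi_{a,V}(r)=\prod_{v\in V}\frac{\omega(a)+\ell_{a,v}(r_v)}{\omega(a)+\bar\ell_{a,v}}.
\]
If the indices are uniform and independent, each factor has mean one, and so does $\Phi_{a,V}$. Moreover,
\begin{equation}\label{eq:phi}
\Phi_{a,V}(r)<2^K\quad\Longrightarrow\quad\sum_{v\in V}\ell_{a,v}(r_v)\le K\omega(a)+2\mu(a).
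\end{equation}
Indeed, $2^z\le1+z\le4^z$ for $z\in[0,1]$, so
$\Phi_{a,V}(r)\ge2^{\sum_{v\in V}\ell_{a,v}(r_v)/\omega(a)}\,4^{-\mu(a)/\omega(a)}$.

Call $a$ \emph{overloaded} if $\Phi_{a,\Up(a)}(h)\ge2^K$, where we use $h(v)$ as the index at $v$. Let $G$ be the graph on $\A$ that joins two profiles when they have a common raise. Every closed neighborhood in $G$ has at most $D$ vertices. A \emph{cluster} is a connected component of the graph on the overloaded profiles that joins two of them when their distance in $G$ is at most two.

\begin{lemma}\label{lem:clusters}
With probability at least $1-2^{-3N-1}$ over $h$, every cluster has fewer than $sD$ members.
\end{lemma}
\begin{proof}
Suppose that a cluster $\C$ has at least $sD$ members. Let $I$ be a maximal subset of $\C$ that is independent in $G$. Every member of $\C$ is within distance one of $I$. Hence $|I|\ge s$, and $I$ is connected in the graph $G^4$ that joins profiles at distance at most four. So there is a set $J$ of exactly $s$ overloaded profiles that is independent in $G$ and connected in $G^4$.

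A connected set of size $s$ is the vertex set of a walk of length $2(s-1)$, and $G^4$ has degree at most $D^4$. Thus there are at most $|\A|D^{8s}$ possible sets $J$. For a fixed $J$, the sets $\Up(a)$ with $a\in J$ are disjoint and have at most $s\Delta$ elements in total. So their members receive independent values of $h$, and the events that the profiles in $J$ are overloaded are independent. By Markov's inequality each has probability at most $2^{-K}$. The union bound gives $|\A|D^{8s}2^{-Ks}\le|\A|2^{-s}\le2^{-3N-1}$.\qed
\end{proof}

For a cluster $\C$, let $V_\C=\bigcup_{a\in\C}\Up(a)$. Overloaded profiles in different clusters are at distance at least three. Therefore the sets $V_\C$ are disjoint, and each set $\Up(a)$ meets at most one of them.

For each cluster with $|\C|<sD$, we choose new indices on $V_\C$ by the method of conditional expectations~\cite{Rag}. Consider
\[
\Psi_\C(r)=\sum_{a:\ \Up(a)\cap V_\C\ne\emptyset}\Phi_{a,\,\Up(a)\cap V_\C}(r).
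\]
This sum has at most $|\C|D<sD^2$ terms, so its mean under uniform independent indices is below $2^K$. Fix the indices of $V_\C$ in lexicographic order, each time minimizing the conditional expectation of $\Psi_\C$. That expectation is obtained by omitting the factors not yet fixed. At the end $\Psi_\C(r)<2^K$, so each of its terms is below $2^K$. For all remaining profiles $v$, let $r_v=h(v)$. This defines $W$.

\begin{lemma}\label{lem:load}
For every $\rho$ and $v$, the set $W(v)$ can be computed in time $\mathrm{poly}(N)$ with access to $\APX$. If all clusters have fewer than $sD$ members, then every profile $a$ satisfies
\[
\sum_{v\in\Up(a)}\ell_{a,v}(r_v)\le2K\omega(a)+4\mu(a).
\]
\end{lemma}
\begin{proof}
In polynomial time we can compute the list of a profile, enumerate its neighbors in $G$, and test whether it is overloaded. To find $r_v$, test the at most $\Delta$ profiles of which $v$ is a raise. If none is overloaded, then $r_v=h(v)$. Otherwise explore their cluster $\C$ by breadth-first search. If the search finds $sD$ members, stop and use $r_v=h(v)$. If not, run the procedure above on $V_\C$. Its outcome depends only on $\C$, and not on where the search started. All numbers involved are rationals of polynomial length.

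For the bound, split $\Up(a)$ into the part that lies in some $V_\C$ and the rest. The first part involves a single cluster, so its load is at most $K\omega(a)+2\mu(a)$ by \eqref{eq:phi}. If $a$ is overloaded, the second part is empty. Otherwise its load is at most the total load on $a$ under $h$, which is at most $K\omega(a)+2\mu(a)$ by \eqref{eq:phi}.\qed
\end{proof}

\subsection{Obtaining $O(\alpha\log n+\log N)$ approximation}
With probability at least $1-2^{-3N}$, the conclusions of Lemmas~\ref{lem:lists} and~\ref{lem:clusters} both hold. Neither of them refers to a particular bid vector.

\begin{lemma}
If both conclusions hold, then $c(H)\le(4+432\lambda+48K)\,\OPT(c)$ for every $c$ under truthful bidding.
\end{lemma}
\begin{proof}
Let $O$ be optimal for the rounded bids $a$. By Lemma~\ref{lem:bottle}(ii), the rounded bids of the sellers with $a_e\le u_e(a)/n$ sum to at most $2a(O)=2\,\OPT(a)$.

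Any other hired seller has $u_e(a)/n<a_e\le\theta_e$. Hence $e\in W(v)$ for $v=(\theta_e,a_{-e})$. If $\theta_e=a_e$, then $e\in W(a)$, and $a(W(a))\le12\lambda\,\OPT(a)$ by Lemma~\ref{lem:lists}(i). If $\theta_e>a_e$, then Lemma~\ref{lem:lists}(i), applied to $v$, gives
\[
\theta_e\le12\,\OPT(v)\le12n\,u_e(a)<12n^2a_e\le2^La_e.
\]
So $v\in\Up(a)$ and $\ell_{a,v}(r_v)=a_e$. By Lemmas~\ref{lem:load} and~\ref{lem:lists}(ii), the rounded bids of these sellers sum to at most $(24K+204\lambda)\,\OPT(a)$.

Altogether $c(H)\le a(H)\le(2+216\lambda+24K)\,\OPT(a)$, and $\OPT(a)\le2\,\OPT(c)$.\qed
\end{proof}

\subsection{Preserving truthfulness}
For every $\rho$, the map $W$ is fixed before any bid is read. So $\theta_e$ depends only on the bids of the other sellers, and the arguments of Sections~\ref{sec:truth} and~\ref{sec:ir} give truthfulness and individual rationality. If $e\in W(a)$, then $b_e\le a_e\le\theta_e$. Hence $H\supseteq W(a)$, and $H$ is feasible. The mechanism evaluates $W$ at no more than $n(2N+1)$ profiles, so it runs in polynomial time by Lemma~\ref{lem:load}. This completes the proof of Theorem~\ref{thm:det}.

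\section{Applications}
In the following examples each of the $n$ edges of a graph is a seller, and no edge is indispensable. The stated ratios hold for universally truthful polynomial time mechanisms. When the underlying algorithm is deterministic and the input length is polynomial in $n$, Corollary~\ref{cor:circuits} gives deterministic truthful circuits with the same ratios up to a constant factor.

\medskip\noindent{\bf Survivable Networks.}
The buyer needs a prescribed number of edge-disjoint paths between each pair of vertices. Jain's $2$-approximation~\cite{Jai} yields ratio $O(\log n)$, with no need to analyze how iterative rounding reacts to a change of bid.

\medskip\noindent{\bf Directed and Group Steiner Trees.}
For directed Steiner tree with $k$ terminals, the algorithm of Charikar et al.~\cite{CCC} yields ratio $O(k^{\varepsilon}\log n)$ for every fixed $\varepsilon>0$. For group Steiner tree, the randomized algorithm of Garg, Konjevod and Ravi~\cite{GKR} yields a polylogarithmic ratio through Section~\ref{sec:remarks}.

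\medskip\noindent{\bf Cuts and Deletions.}
Here the buyer pays sellers to give up their edges, and any superset of a valid deletion set is feasible. The algorithm of Even et al.~\cite{ENSS} yields ratio $O(\log^2n\log\log n)$ for feedback arc set. R\"acke's algorithm~\cite{Rac} yields ratio $O(\log^2n)$ for minimum bisection.

\begin{thebibliography}{99}
\bibitem{AFG} G. Aggarwal, A. Fiat, A. V. Goldberg, J. D. Hartline, N. Immorlica, M. Sudan. Derandomization of auctions. STOC 2005.
\bibitem{Alo} N. Alon. A parallel algorithmic version of the local lemma. Random Structures \& Algorithms 2(4), 1991.
\bibitem{ARVX} N. Alon, R. Rubinfeld, S. Vardi, N. Xie. Space-efficient local computation algorithms. SODA 2012.
\bibitem{AT} A. Archer, \'E. Tardos. Truthful mechanisms for one-parameter agents. FOCS 2001.
\bibitem{BKS} M. Babaioff, R. D. Kleinberg, A. Slivkins. Truthful mechanisms with implicit payment computation. J. ACM 62(2), 2015.
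\bibitem{BLP} M. Babaioff, R. Lavi, E. Pavlov. Single-value combinatorial auctions and algorithmic implementation in undominated strategies. J. ACM 56(1), 2009.
\bibitem{Bec} J. Beck. An algorithmic approach to the Lov\'asz local lemma I. Random Structures \& Algorithms 2(4), 1991.
\bibitem{BKV} P. Briest, P. Krysta, B. V\"ocking. Approximation techniques for utilitarian mechanism design. SIAM J. Comput. 40(6), 2011.
\bibitem{CCC} M. Charikar, C. Chekuri, T. Cheung, Z. Dai, A. Goel, S. Guha, M. Li. Approximation algorithms for directed Steiner problems. J. Algorithms 33(1), 1999.
\bibitem{CIL} S. Chawla, N. Immorlica, B. Lucier. On the impossibility of black-box transformations in mechanism design. STOC 2012; arXiv:1109.2067.
\bibitem{DR} S. Dughmi, T. Roughgarden. Black-box randomized reductions in algorithmic mechanism design. SIAM J. Comput. 43(1), 2014.
\bibitem{ENSS} G. Even, J. Naor, B. Schieber, M. Sudan. Approximating minimum feedback sets and multicuts in directed graphs. Algorithmica 20(2), 1998.
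\bibitem{GKR} N. Garg, G. Konjevod, R. Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. J. Algorithms 37(1), 2000.
\bibitem{GLT} E. Gergatsouli, B. Lucier, C. Tzamos. The complexity of black-box mechanism design with priors. EC 2019.
\bibitem{HL} J. D. Hartline, B. Lucier. Bayesian algorithmic mechanism design. STOC 2010.
\bibitem{HWZ} Z. Huang, L. Wang, Y. Zhou. Black-box reductions in mechanism design. APPROX 2011.
\bibitem{Jai} K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. Combinatorica 21(1), 2001.
\bibitem{LS} R. Lavi, C. Swamy. Truthful and near-optimal mechanism design via linear programming. J. ACM 58(6), 2011.
\bibitem{MS12} H. Minooei, C. Swamy. Truthful mechanism design for multidimensional covering problems. WINE 2012; arXiv:1211.3201.
\bibitem{MS13} H. Minooei, C. Swamy. Near-optimal and robust mechanism design for covering problems with correlated players. WINE 2013; arXiv:1311.6883.
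\bibitem{Mye} R. B. Myerson. Optimal auction design. Math. Oper. Res. 6(1), 1981.
\bibitem{NR} N. Nisan, A. Ronen. Computationally feasible VCG mechanisms. J. Artif. Intell. Res. 29, 2007.
\bibitem{QLB} Query lower bounds for black-box dominant-strategy truthful reductions. arXiv:2612.35189, 2026.
\bibitem{Rac} H. R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
\bibitem{Rag} P. Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. J. Comput. Syst. Sci. 37(2), 1988.
\bibitem{RTVX} R. Rubinfeld, G. Tamir, S. Vardi, N. Xie. Fast local computation algorithms. ICS 2011.
\bibitem{Suk} W. Suksompong. On black-box transformations in downward-closed environments. arXiv:1707.00230, 2017.
\end{thebibliography}
\end{document}
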